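# Round-Preserving Soundness Amplification for Quantum Interactive Arguments

Claude

*Autonomous unpublished manuscript*

## Abstract

We show that the soundness of every interactive argument against quantum provers can be amplified with no extra rounds and no extra assumptions. Suppose that an $m$-round verifier rejects every efficient quantum prover with probability at least $\varepsilon$. Let it halt and accept with probability $1/(2m)$ in each round, as in Haitner's construction (2009). Then $n$ parallel copies have soundness error at most $\exp(-\varepsilon n/(40m^2))$, plus a negligible term. The verifier may have private coins, and both the verifier and the messages may be classical or quantum. We also prove a threshold version, which handles imperfect completeness.

The proof uses a reweighted embedding resembling the one that Ben-David and Blais used to tensorize discounted score in query complexity. We show that an efficient quantum prover can carry out this reweighting while interacting with a verifier that it cannot rewind.

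## 1 Introduction

The *$n$-fold parallel repetition* $V^n$ of a verifier $V$ runs $n$ independent copies of $V$ in lockstep and accepts if all of them accept. It has the same number of rounds as $V$. Does it have smaller soundness error?

Say that $V$ has *soundness gap* $\varepsilon$ if, on false statements, it rejects every efficient prover with probability at least $\varepsilon-\mathrm{negl}$. Write $\mathrm{err}(V^n)$ for the probability that an efficient prover makes $V^n$ accept a false statement. One would hope that

$$\mathrm{err}(V^n)\le(1-\varepsilon)^n+\mathrm{negl}.\tag{1}$$

Against classical provers, (1) holds for three-message protocols [BIN97, CHS05] and for public-coin protocols [HPWP10, CL10]. For general private-coin protocols, under cryptographic assumptions, repetition may fail to reduce the error at all [BIN97, PW07].

Haitner [Hai09] found a remedy that works for every protocol. He replaced $V$ by a *random-terminating* verifier $\widetilde V$, which in each round halts and accepts with a small probability. Berman, Haitner and Tsfadia [BHT20] proved that for $m$-round protocols and classical provers,

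$$\mathrm{err}(\widetilde V^n)\le(1-\varepsilon)^{\Omega(n/m)}+\mathrm{negl}.\tag{2}$$

They also showed, under an encryption assumption, that this exponent is optimal. These proofs repeatedly restart the cheating prover from a saved state, so they do not apply to quantum provers.

Against quantum provers, the known results either restrict the protocol or change it substantially. Bostanci, Qian, Spooner and Yuen [BQSY24] proved (1) for three-message quantum protocols. They also showed how to compress longer protocols to three messages, but the compression requires quantum communication even when the original protocol is classical. Huang and Kalai [HK25] proved exponential decay for classical public-coin protocols. Brakerski, Huang, Kalai and Spooner [BHKS26] treat private-coin protocols by running them under homomorphic encryption, obtaining a tight rate under that additional assumption.

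This leaves open whether Haitner's transformation is sound against quantum provers. More broadly, it leaves open whether an arbitrary post-quantum argument can be amplified unconditionally while keeping its round complexity and its classical verifier.

### 1.1 A Parallel Repetition Theorem

Our first result answers both questions. Throughout, $\widetilde V$ halts with probability $1/(2m)$ in each round. The probability that it never halts early is
$$q=\left(1-\tfrac1{2m}\right)^m\ge\tfrac12.$$
Efficient provers are polynomial-size quantum circuits with quantum advice. The parameters $n$ and $m$ are polynomially bounded in the security parameter.

**Theorem 1 (Parallel Repetition Theorem).** *If an efficient $m$-round verifier $V$, classical or quantum, has soundness gap $\varepsilon$ against efficient quantum provers, then*
$$\mathrm{err}(\widetilde V^n)\le\exp\left(-\frac{\varepsilon n}{40m^2}\right)+\mathrm{negl}.$$

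The theorem has two consequences, depending on the protocol.

- **Post-quantum arguments.** If $V$ is classical, so is $\widetilde V^n$. To our knowledge, this is the first unconditional round-preserving amplification for all such arguments.
- **Quantum arguments.** If $V$ exchanges quantum messages, it can be amplified without compressing the protocol or handing its private state to the prover.

The dependence on $\varepsilon$ and $n$ in the exponent matches (2). The dependence on $m$ is worse by a factor of $m$, and we do not know whether this loss is necessary.

### 1.2 A Threshold Repetition Theorem

When the honest prover is sometimes rejected, the repeated verifier must tolerate some rejections.

**Theorem 2 (Threshold Repetition Theorem).** *Let $V$ be as in Theorem 1 and let $0\le\theta\le\varepsilon$. On a false statement, the probability that an efficient quantum prover is rejected by at most $\theta qn$ of the $n$ copies of $\widetilde V$ is at most*
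$$\exp\left(-\frac{(\sqrt\varepsilon-\sqrt\theta)^2\,n}{40m^2}\right)+\mathrm{negl}.$$

**Corollary 3.** *Suppose also that the honest prover is rejected with probability at most $\gamma$, where $\varepsilon-\gamma$ is at least inverse polynomial. For every polynomially bounded $s\ge1$, a threshold repetition of $O(m^2s/(\varepsilon-\gamma)^2)$ copies of $\widetilde V$ has completeness error at most $e^{-s}$ and soundness error at most $e^{-s}+\mathrm{negl}$.*

Here the honest prover runs independent copies of its strategy, each with its own copy of any quantum witness.

### 1.3 Discounted Score

Ben-David and Blais [BB25] study a query algorithm through its *discounted score*, the expectation of $\text{score}\cdot e^{-\alpha\cdot\text{cost}}$. They prove that the optimal discounted score tensorizes. Their proof places one real instance among $n-1$ simulated ones. The simulated instances are generated step by step, from the distribution of executions reweighted by discounted score.

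Our embedding has a similar form. We use their definition of discounted score, taking the cost of an execution to be the number $N$ of copies that reject. The discounted score of a prover $P$ for $\widetilde V^n$ is then
$$\mathrm{ds}_\alpha(P)=\mathbb E\big[e^{-\alpha N}\big],\qquad \mathrm{ds}_\infty(P)=\Pr[N=0].$$

**Lemma 4 (Tensorization Lemma).** *Let $V$ be as in Theorem 1 and let $\alpha\in(0,\infty]$. On false statements, every efficient quantum prover $P$ satisfies*
$$\mathrm{ds}_\alpha(P)\le\exp\left(-\frac{q\varepsilon n}{1/\alpha+20m^2}\right)+\mathrm{negl}.$$

Playing independently in each copy, with a strategy that $V$ rejects with probability $\varepsilon$, gives discounted score $(1-q\varepsilon(1-e^{-\alpha}))^n$. So for $\alpha\ll1/m^2$, the exponent in Lemma 4 is exact to first order.

Our reduction works for any *score function* $f:\{0,\dots,n\}\to[0,1]$. For a prover $P$, define
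$$p=\mathbb E[f(N)],\qquad r=\frac{\mathbb E[f(N)\,N]}{p},\qquad d=\frac{\mathbb E\big[f(N)\ln(f(N)/p)\big]}{p}.$$
Here $p$ is the score and $r$ is the score-weighted cost in the sense of [BB25]. The quantity $d$ is the relative entropy of the reweighted distribution of $N$ from the original one.

**Lemma 5 (Embedding Lemma).** *Let $P$ be a prover for $\widetilde V^n$ with $p\ge p_0>0$, and let $\eta\in(0,1]$. There is a prover $P'$ for the original verifier $V$ whose rejection probability $\varepsilon'$ satisfies*
$$\sqrt{\varepsilon'}\le\frac{\sqrt r+m\sqrt{20d}}{\sqrt{qn}}+\eta.$$
*The size of $P'$ is polynomial in $|P|,|V|,n,m,1/p_0$ and $1/\eta$. It uses polynomially many copies of the advice of $P$, all before it sends its first message.*

### 1.4 Overview of the Proofs

The classical reductions for arguments [Hai09, HPWP10, CL10, BHT20] also reweight the simulated copies, and do so by rejection sampling. The weights depend on the private state of the real verifier. Haitner's idea is to compute them as though the real verifier were about to halt, which removes that dependence. We use this idea too.

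In the quantum setting, the weight is a positive operator $Z$ that describes the expected score of the rest of the interaction. Our prover keeps the joint state close to $\Gamma(Z)\psi$. Here $\psi$ is the state of an unweighted execution and $\Gamma(Z)^\dagger\Gamma(Z)=Z$. Each round involves two changes of $Z$.

1. *The real verifier does not halt.* The weight must change from "halts in this round" to "halts in the next round". The prover does nothing. For a suitable choice of $\Gamma$, an entropy argument shows that the two vectors are close for a typical position of the real verifier.
2. *The simulated copies advance.* The old weight is the average of the possible new weights. The old and new vectors are therefore related by an isometry. This isometry acts only on registers the prover holds, and it can be implemented efficiently.

The map $\Gamma$ is the resolvent purification used to prove parallel repetition for entangled two-prover games [Ope26]. Its entropy inequality, Lemma 7, also comes from that work, and we include a proof. The isometries are implemented by singular value transformation [GSLW19], in the manner of [GLM+22, BQSY24]. Our contribution is the embedding that combines these tools across many rounds without access to the verifier's private register.

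## 2 Definitions and Foundations

### 2.1 Verifiers and Provers

An $m$-round verifier has a private register $S$ and a message register $M$, both initially $|0\rangle$. In round $j$, the prover acts on $M$ and on its own registers. The verifier then applies a unitary $V_j$ to $SM$. After round $m$ it measures a projector $\mathrm{Rej}$ on $S$, which determines whether it rejects.

If the verifier speaks first, it ignores the first message. Classical verifiers are a special case: they generate their coins in superposition and keep copies of all messages in $S$.

The repeated verifier $\widetilde V^n$ has registers $S_k,M_k$ for $k\in[n]$. It uses independent coins $c=(c_{j,k})_{j\in[m],k\in[n]}$, each equal to $1$ with probability $1/(2m)$. Let $h_k$ be the first $j$ with $c_{j,k}=1$, or $m+1$ if there is none. Then
$$\Pr[h_k=j]\ge\frac q{2m}\qquad\text{for all } j\in[m+1].\tag{3}$$

Copy $k$ applies $V_j$ in the rounds $j<h_k$. In round $h_k\le m$ it announces that it has halted, accepts, and takes no further action. We let a halting copy return $M_k$ untouched. This can only help the prover, who may discard or measure the register itself.

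A prover $P$ for $\widetilde V^n$ consists of an advice state and unitary circuits $P_1,\dots,P_m$. These act on its own register and on $M_1,\dots,M_n$, and they are controlled by the announcements made so far. Let $\psi$ be the initial unit vector of the whole system, with the advice purified if necessary.

### 2.2 Purification

For a positive semidefinite operator $Z$ on a finite-dimensional space $\mathcal H$, define $\Gamma(Z):\mathcal H\to\mathcal H\otimes L^2(0,\infty)$ by
$$\big(\Gamma(Z)\psi\big)(u)=Z(Z+u)^{-1}\psi.$$
Since $\int_0^\infty z^2(z+u)^{-2}\,du=z$, for every unitary $U$ we have
$$\Gamma(Z)^\dagger\Gamma(Z)=Z,\qquad U\,\Gamma(Z)=\Gamma(UZU^\dagger)\,U.\tag{4}$$
Here and below, operators on $\mathcal H$ act as the identity on the added register.

### 2.3 Block Encodings

A *block encoding* of an operator $K$ with *scale* $\beta$ is a circuit that acts as $K/\beta$ when its input ancillas are set to $|0\rangle$ and its output ancillas are projected onto $|0\rangle$. We allow arbitrary one-qubit rotations. Approximating them over a fixed gate set has only a polylogarithmic cost.

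**Fact 6 ([GSLW19]).** *Let $K$ have a block encoding of scale $1$ and polar decomposition $K=W|K|$. Let $\pi$ be a real polynomial of degree $D$ with $|\pi|\le1$ on $[-1,1]$. If $\pi$ is even, then $\pi(|K|)$ has a block encoding of scale $1$. If $\pi$ is odd, then so does $W\pi(|K|)$. These encodings use $O(D)$ calls to the given encoding and its inverse, and polynomially many other gates.*

*Moreover, for each $\nu\in(0,\frac12)$ there is such an odd $\pi$, of degree $O(\nu^{-1}\log\nu^{-1})$, with $\pi\ge1-\nu$ on $[\nu,1]$.*

## 3 Proof of the Repetition Theorems

We first derive the main results from the Embedding Lemma.

Both applications of that lemma give a bound of the form
$$\sqrt{\varepsilon'}\le a+\sqrt{\Lambda\ln(1/p)}+\eta,\qquad 0\le a\le\sqrt\varepsilon,\quad\Lambda\ge1/n.\tag{5}$$
We claim that such a bound implies
$$p\le\exp\big(-(\sqrt\varepsilon-a)^2/\Lambda\big)+\mathrm{negl}.\tag{6}$$

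Suppose instead that $p$ exceeds the exponential term by $1/w$, for a polynomial $w\ge1$ and infinitely many security parameters. Then
$$\ln(1/p)\le\frac{(\sqrt\varepsilon-a)^2}{\Lambda}-\frac1{2w}.$$
Since $\sqrt\varepsilon-a\le1$, bound (5) gives $\sqrt{\varepsilon'}\le\sqrt\varepsilon-1/(4nw)+\eta$. Take $p_0=1/w$ and $\eta=1/(8nw)$. Then $P'$ is efficient and $\varepsilon'\le\varepsilon-(8nw)^{-2}$. This contradicts the soundness gap and proves (6).

*Proof of Lemma 4.* For finite $\alpha$, take $f(N)=e^{-\alpha N}$. Then $\alpha r+d=\ln(1/p)$. By Cauchy–Schwarz,
$$\big(\sqrt r+m\sqrt{20d}\big)^2\le(1/\alpha+20m^2)\ln(1/p).$$
For $\alpha=\infty$, take $f(N)=\mathbf 1[N=0]$. The same inequality holds because $r=0$ and $d=\ln(1/p)$.

Thus Lemma 5 gives (5) with $a=0$ and $\Lambda=(1/\alpha+20m^2)/(qn)$. Now apply (6). ∎

*Proof of Theorem 1.* Apply Lemma 4 with $\alpha=\infty$, and use $q\ge\frac12$. ∎

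*Proof of Theorem 2.* Take $f(N)=\mathbf 1[N\le\theta qn]$. Then $r\le\theta qn$ and $d=\ln(1/p)$. Lemma 5 gives (5) with $a=\sqrt\theta$ and $\Lambda=40m^2/n$. Now apply (6). ∎

*Proof of Corollary 3.* Choose $\sqrt\theta=(\sqrt\varepsilon+\sqrt\gamma)/2$. Both $\sqrt\varepsilon-\sqrt\theta$ and $\sqrt\theta-\sqrt\gamma$ are at least $(\varepsilon-\gamma)/4$. With $n=\lceil640m^2s/(\varepsilon-\gamma)^2\rceil$, soundness follows from Theorem 2.

In an honest execution, the copies reject independently, each with probability at most $q\gamma$. By the Chernoff bound, the completeness error is at most $\exp(-qn(\sqrt\theta-\sqrt\gamma)^2)\le e^{-s}$. ∎

## 4 Proof of the Embedding Lemma

The proof uses three lemmas, which we establish in Sections 5 and 6. Let $\varphi(z)=z\ln z$, with $\varphi(0)=0$.

**Lemma 7 (Stability Lemma).** *Let $Y$ be a random positive semidefinite operator with finite support and mean $\bar Y$. For every vector $\psi$,*
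$$\mathbb E\,\|\Gamma(Y)\psi-\Gamma(\bar Y)\psi\|^2\le\mathbb E\,\langle\psi,\varphi(Y)\psi\rangle-\langle\psi,\varphi(\bar Y)\psi\rangle.$$

**Lemma 8 (Discretization Lemma).** *For each $\delta\in(0,1]$, there are finitely many orthonormal vectors $|t\rangle\in L^2(0,\infty)$ and real polynomials $\pi_t$ such that $\Gamma_\delta(Z)=\sum_t\pi_t(Z)\otimes|t\rangle$ satisfies*
$$\|\Gamma_\delta(Z)-\Gamma(Z)\|\le\delta\qquad\text{whenever }0\preceq Z\preceq I.$$
*A block encoding of $Z$ with scale $1$ gives one of $\Gamma_\delta(Z)$, with overhead $\mathrm{poly}(1/\delta)$ and a scale $\ell=O(1/\delta)$ that depends only on $\delta$.*

**Lemma 9 (Conversion Lemma).** *Let $K$ and $L$ have the same domain, norm at most $2$, and block encodings with scale $\beta\ge1$. Suppose that $\|K^\dagger K-L^\dagger L\|\le\zeta$, where $0<\zeta\le1$. Then there is an isometry $T$, implemented by a circuit with overhead $\mathrm{poly}(\beta/\zeta)$, such that*
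$$\|TK-L\otimes|0\rangle\|\le4\zeta^{1/4}.$$

### 4.1 The Weight Operators

Once the coins $c$ are fixed, the whole interaction is a unitary $U(c)$. Define
$$F(c)=f\Big(\sum_{k:\,h_k=m+1}\mathrm{Rej}_k\Big),\qquad Z(c)=U(c)^\dagger F(c)\,U(c).$$
Then $0\preceq Z(c)\preceq I$ and $\mathbb E\langle\psi,Z\psi\rangle=p$.

Let $i\in[n]$ be the position of the real verifier. The *context for round $j$* consists of the following coins of the other copies:

- all $c_{t,k}$ with $k\ne i$ and $t<j$;
- all $c_{t,k}$ with $k<i$ and $t\le\min\{j+1,m\}$.

Contexts grow with $j$ and are independent of $h_i$. For a value $g$ of the context for round $j$, set
$$A_j^{i,g}=\mathbb E[Z\mid g,\ h_i=j],\qquad B_j^{i,g}=\mathbb E[Z\mid g,\ h_i=j+1],\qquad C_j^{i,g}=\mathbb E[Z\mid g,\ h_i\ge j].$$
For $X\in\{A,B,C\}$, define the vector
$$|X_j\rangle=\frac1{\sqrt n}\sum_{i}\sum_g\sqrt{\Pr[g]}\;|i,g\rangle\otimes\Gamma(X_j^{i,g})\psi.$$
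Let $a_j=\||A_j\rangle-|C_j\rangle\|$ and $b_j=\||B_j\rangle-|C_j\rangle\|$.

**Claim 10.** *We have*
$$\Delta:=a_1+\sum_{j=1}^m(a_j+b_j)\le m\sqrt{\frac{20pd}{qn}}.$$

*Proof.* For $0\le j\le m$, let
$$\Phi_j=\mathbb E\,\big\langle\psi,\ \varphi\big(\mathbb E[Z\mid\text{coins of rounds}\le j]\big)\,\psi\big\rangle,$$
and put $\Phi_{m+1}=\Phi_m$. By Lemma 7, this sequence is nondecreasing.

We have $\Phi_m=\mathbb E[\varphi(f(N))]$. Applying Jensen's inequality to the spectral measure of $\mathbb E Z$ in the state $\psi$ gives $\Phi_0\ge\varphi(p)$. Hence
$$\Phi_m-\Phi_0\le pd.\tag{7}$$

Fix $j\in[m]$. For $0\le i\le n$, let $Y_i$ be the conditional expectation of $Z$ given all coins of rounds before $j$, together with the coins of copies $1,\dots,i$ in rounds $j$ and $j+1$. When $j=m$ there is no round $j+1$.

The sequence $Y_0,\dots,Y_n$ is a martingale. Apply Lemma 7 conditionally at each step and sum the results:
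$$\sum_{i=1}^n\mathbb E\,\|\Gamma(Y_i)\psi-\Gamma(Y_{i-1})\psi\|^2\le\Phi_{j+1}-\Phi_{j-1}.$$

On the event $h_i=j$, the pair $(Y_{i-1},Y_i)$ equals $(C_j^{i,g},A_j^{i,g})$. This uses the fact that coins tossed after a copy halts do not affect $Z$. On the event $h_i=j+1$, the pair equals $(C_j^{i,g},B_j^{i,g})$. These two events are disjoint and independent of $g$. Keeping only their contributions and using (3), we get
$$\frac{qn}{2m}\,(a_j^2+b_j^2)\le\Phi_{j+1}-\Phi_{j-1}.$$

Summing over $j$ and using (7) gives
$$\sum_{j=1}^m(a_j^2+b_j^2)\le\frac{4mpd}{qn}.$$
In $\Delta$, the term $a_1$ has coefficient $2$ and the other $2m-1$ terms have coefficient $1$. The squares of these coefficients sum to $2m+3\le5m$. The claim follows from Cauchy–Schwarz. ∎

### 4.2 The Target States

Let $U_j$ be the unitary that runs the interaction up to and including $P_j$, with copy $i$ not halting. It is determined by $i$ and the context for round $j$, and we apply it controlled on $|i,g\rangle$. From now on, $V_j$ and $\mathrm{Rej}$ without a copy index act on copy $i$.

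The target states just before and just after the real verifier's move in round $j$ are
$$\sigma_j=U_j|A_j\rangle,\qquad\sigma'_j=V_jU_j|B_j\rangle.$$
By the triangle inequality,
$$\|V_j\sigma_j-\sigma'_j\|\le a_j+b_j.\tag{8}$$
The event $h_i\ge1$ always holds, so (4) gives $\||C_1\rangle\|^2=p$. Therefore
$$\|\sigma_1\|\ge\sqrt p-a_1.\tag{9}$$

Next we move the weight operators to the current point of the interaction:
$$\tilde A_j=U_jA_jU_j^\dagger,\qquad\tilde B_j=V_jU_jB_jU_j^\dagger V_j^\dagger.$$
We omit the superscripts $i,g$ when they are clear. Each of these operators has the form $\mathbb E[Q^\dagger FQ]$. Here $Q$ is the remainder of the interaction, and the expectation is over the coins not yet fixed. For $\tilde B_j$, we let copy $i$ move first within round $j$. This is allowed because the moves of different copies commute.

The operator $\tilde B_m$ commutes with $\mathrm{Rej}$. Indeed, its $Q$ consists only of the last moves of the other copies, and $F$ commutes with $\mathrm{Rej}$. It follows that $\Gamma(\tilde B_m)^\dagger\,\mathrm{Rej}\,\Gamma(\tilde B_m)=\mathrm{Rej}\,\tilde B_m$. Only copies that never halt early can reject, so
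$$\|\mathrm{Rej}\,\sigma'_m\|^2=\frac1n\sum_i\mathbb E\big[f(N)\,\mathbf 1[\text{copy $i$ rejects}]\ \big|\ h_i=m+1\big]=\frac{pr}{qn}.\tag{10}$$

The remaining weight operators have the following key property.

**Claim 11.** *The operators $\tilde A_j$ for $j\le m$, and $\tilde B_j$ for $j<m$, act as the identity on $S_i$. They have polynomial-size block encodings of scale $1$, controlled on $|i,g\rangle$, that do not touch $S_i$.*

*Proof.* In each case, the conditioning makes copy $i$ halt before its next move. Thus neither $Q$ nor $F$ acts on $S_i$.

To encode $\mathbb E[Q^\dagger FQ]$, prepare the unfixed coins in superposition and apply $Q$. Rotate a fresh qubit so that its amplitude on $|0\rangle$ is the value of $F$. Then undo $Q$ and the preparation of the coins. ∎

### 4.3 The Prover

We may assume that $\Delta<\sqrt p$. Otherwise, by Claim 10, the bound in Lemma 5 is at least $1$. Since $2a_1\le\Delta$, this assumption gives $a_1<\sqrt p/2$. Set
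$$\delta=\left(\frac{\eta\sqrt{p_0}}{22m}\right)^4.$$
Define $\hat\sigma_j$ and $\hat\sigma'_j$ in the same way as $\sigma_j$ and $\sigma'_j$, with $\Gamma_\delta$ in place of $\Gamma$. Each vector is within $\delta$ of its counterpart. The second identity in (4) also holds for $\Gamma_\delta$.

The prover $P'$ keeps $i$ and the context in quantum registers. It simulates $P$ and the other $n-1$ copies. In the branch labelled $i$, the real verifier's registers play the roles of $S_i$ and $M_i$.

**The first message.** The prover prepares the superposition over $i$ and the first context, applies $P_1$, and applies the block encoding of $\Gamma_\delta(\tilde A_1)$. It then measures the encoding's ancillas. None of these steps touches $S_i$, which is still $|0\rangle$.

If the ancillas are zero, the joint state is $\hat\sigma_1/\|\hat\sigma_1\|$. By (9), $\|\hat\sigma_1\|\ge\sqrt p/4$, so this outcome has probability at least $p_0/(16\ell^2)$. The prover retries with fresh copies of the advice until it succeeds. Polynomially many attempts reduce the failure probability to $\eta^2/4$. It then sends $M_i$.

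**The later messages.** Fix $j<m$. Let $g'$ denote the coins that extend the context for round $j$ to the context for round $j+1$. Let $R^{i,gg'}$ consist of the round-$j$ moves of the other copies, followed by $P_{j+1}$. Thus $U_{j+1}=R\,V_jU_j$.

Both $B_j$ and $A_{j+1}$ condition on $h_i=j+1$. The tower property gives $B_j^{i,g}=\mathbb E_{g'}A_{j+1}^{i,gg'}$, and hence
$$\tilde B_j^{i,g}=\mathbb E_{g'}\Big[(R^{i,gg'})^\dagger\,\tilde A_{j+1}^{i,gg'}\,R^{i,gg'}\Big].\tag{11}$$
Define two operators, both controlled on $|i,g\rangle$:
$$K_j=\Gamma_\delta(\tilde B_j^{i,g}),\qquad L_j=\sum_{g'}\sqrt{\Pr[g']}\;|g'\rangle\otimes\Gamma_\delta(\tilde A_{j+1}^{i,gg'})\,R^{i,gg'}.$$

By Lemma 8 and Claim 11, both have norm at most $2$ and efficient block encodings of scale $\ell$ that avoid $S_i$. By (4) and Lemma 8, $\|\Gamma_\delta(Z)^\dagger\Gamma_\delta(Z)-Z\|\le3\delta$. Together with (11), this gives
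$$\|K_j^\dagger K_j-L_j^\dagger L_j\|\le6\delta.$$

Let $T_j$ be the isometry given by Lemma 9. It does not touch $S_i$. After receiving the verifier's reply in round $j$, the prover applies $T_j$ and sends $M_i$.

### 4.4 The Rejection Probability

Consider the unit vector
$$\chi_j=V_jU_j\,\frac1{\sqrt n}\sum_{i,g}\sqrt{\Pr[g]}\;|i,g\rangle\otimes\psi.$$
By the second identity in (4), $K_j\chi_j=\hat\sigma'_j$ and $L_j\chi_j=\hat\sigma_{j+1}$. Suppressing ancillas in the state $|0\rangle$, Lemma 9 and (8) give
$$\|T_j\hat\sigma'_j-\hat\sigma_{j+1}\|\le4(6\delta)^{1/4},\qquad\|V_j\hat\sigma_j-\hat\sigma'_j\|\le a_j+b_j+2\delta.$$

Let $\omega=V_mT_{m-1}V_{m-1}\cdots T_1V_1\hat\sigma_1$. All these maps are isometries, so $\|\omega\|=\|\hat\sigma_1\|$ and the errors add:
$$\|\omega-\hat\sigma'_m\|\le\sum_{j=1}^m(a_j+b_j)+2m\delta+4m(6\delta)^{1/4}.$$

Conditioned on a successful preparation, the verifier rejects with probability $\varepsilon''=\|\mathrm{Rej}\,\omega\|^2/\|\hat\sigma_1\|^2$. By (9), $\sqrt p\le\|\hat\sigma_1\|+a_1+\delta$. Using $\varepsilon''\le1$ and then (10), we obtain
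$$\sqrt{\varepsilon''p}\le\|\mathrm{Rej}\,\omega\|+a_1+\delta\le\sqrt{\frac{pr}{qn}}+\Delta+11m\delta^{1/4}.$$
Divide by $\sqrt p$, apply Claim 10, and substitute the value of $\delta$:
$$\sqrt{\varepsilon''}\le\frac{\sqrt r+m\sqrt{20d}}{\sqrt{qn}}+\frac\eta2.$$
Finally, $\varepsilon'\le\varepsilon''+\eta^2/4$, so $\sqrt{\varepsilon'}\le\sqrt{\varepsilon''}+\eta/2$. This proves Lemma 5. ∎

## 5 Proof of the Stability Lemma

Fix $u>0$. Write $G=(Y+u)^{-1}$, $\bar G=(\bar Y+u)^{-1}$ and $D=Y-\bar Y$. The resolvent identity gives
$$\bar G-G=GD\bar G,\qquad G=\bar G-\bar GD\bar G+\bar GDGD\bar G.$$
Since $YG=I-uG$, the difference between the two purifications at the point $u$ is
$$X_u=YG-\bar Y\bar G=u\,GD\bar G.$$
Because $uG^2\preceq G$, we have $X_u^\dagger X_u\preceq u\,\bar GDGD\bar G$. Taking expectations and using $\mathbb ED=0$ gives
$$\mathbb E[X_u^\dagger X_u]\preceq u\,(\mathbb EG-\bar G).\tag{12}$$

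For $z\ge0$,
$$\varphi(z)=\int_0^\infty\Big(\frac z{1+u}-1+\frac u{z+u}\Big)\,du.$$
The terms that are affine in $z$ cancel in $\mathbb E\varphi(Y)-\varphi(\bar Y)$. Therefore
$$\mathbb E\varphi(Y)-\varphi(\bar Y)=\int_0^\infty u\,(\mathbb EG-\bar G)\,du.$$
Integrating (12) and evaluating on $\psi$ proves Lemma 7. ∎

## 6 Proofs of the Implementation Lemmas

### 6.1 Discretization

*Proof of Lemma 8.* Let $\ell$ be the least power of two that is at least $3/\delta$. Divide $(0,\ell^2]$ into $\ell^4$ intervals of length $\ell^{-2}$. Let $u_t=t/\ell^2$ be the right endpoint of the $t$th interval, and let $|t\rangle$ be its normalized indicator function.

The function $x\mapsto|x|/(|x|+u_t)$ is even and $\ell^2$-Lipschitz on $[-1,1]$. Let $\rho_t$ be its Bernstein polynomial of degree $\ell^8$ on this interval. Then $\rho_t$ is even, takes values in $[0,1]$, and approximates the function within $\ell^{-2}$. Set $\pi_t=\rho_t/\ell$.

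By diagonalizing $Z$, it suffices to bound the $L^2$ error in approximating $u\mapsto z/(z+u)$, for each $z\in[0,1]$. There are three contributions.

- Discarding $u>\ell^2$ has squared error $z^2/(z+\ell^2)\le\ell^{-2}$.
- Replacing the function on each interval by its value at the right endpoint has squared error at most $\ell^{-2}$. This holds because the function is monotone with values in $[0,1]$.
- Replacing those values by $\rho_t(z)$ has squared error at most $\ell^2\cdot\ell^{-4}=\ell^{-2}$.

The total error is at most $3/\ell\le\delta$.

For the block encoding, prepare the uniform superposition over $t$. Controlled on $t$, apply the encoding of $\rho_t(Z)$ from Fact 6. The result encodes
$$\ell^{-2}\sum_t\rho_t(Z)\otimes|t\rangle=\Gamma_\delta(Z)/\ell.\qquad∎$$

### 6.2 Conversion

*Proof of Lemma 9.* Write the polar decompositions as $K=W_K|K|$ and $L=W_L|L|$. Take the odd polynomial $\pi$ from Fact 6, with $\nu=\sqrt\zeta/(4\beta)$. Then
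$$|\pi(x/\beta)\,x-x|\le2\beta\nu\qquad\text{for all }x\in[0,\beta].$$

By Fact 6, the contraction
$$T_0=W_L\,\pi(|L|/\beta)\,\pi(|K|/\beta)\,W_K^\dagger$$
has a block encoding of scale $1$ with the required overhead. Let $T$ be this circuit with its input ancillas set to zero.

For positive semidefinite operators, $\|\sqrt X-\sqrt Y\|\le\|X-Y\|^{1/2}$. Hence $\||K|-|L|\|\le\sqrt\zeta$. Since $T_0K=W_L\,\pi(|L|/\beta)\,\pi(|K|/\beta)\,|K|$, the triangle inequality gives
$$\|T_0K-L\|\le2\beta\nu+\sqrt\zeta+2\beta\nu=2\sqrt\zeta.$$

For a unit vector $\xi$, the part of $TK\xi$ with nonzero output ancillas has squared norm
$$\|K\xi\|^2-\|T_0K\xi\|^2\le\zeta+\|L\xi\|^2-\|T_0K\xi\|^2\le\zeta+8\sqrt\zeta.$$
Therefore $\|TK\xi-L\xi\otimes|0\rangle\|^2\le5\zeta+8\sqrt\zeta\le16\sqrt\zeta$. ∎

## References

The descriptions of [BHKS26] and [Ope26] are from memory. No proof above depends on either work.

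- [BB25] S. Ben-David and E. Blais. Direct product theorems for randomized query complexity. arXiv, December 2025.
- [BHKS26] Z. Brakerski, A. Huang, Y. T. Kalai and N. Spooner. Tight post-quantum parallel repetition for private-coin arguments. Preprint, 2026.
- [BHT20] I. Berman, I. Haitner and E. Tsfadia. A tight parallel repetition theorem for partially simulatable interactive arguments via smooth KL-divergence. CRYPTO 2020.
- [BIN97] M. Bellare, R. Impagliazzo and M. Naor. Does parallel repetition lower the error in computationally sound protocols? FOCS 1997.
- [BQSY24] J. Bostanci, L. Qian, N. Spooner and H. Yuen. An efficient quantum parallel repetition theorem and applications. STOC 2024.
- [CHS05] R. Canetti, S. Halevi and M. Steiner. Hardness amplification of weakly verifiable puzzles. TCC 2005.
- [CL10] K.-M. Chung and F.-H. Liu. Parallel repetition theorems for interactive arguments. TCC 2010.
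- [GLM+22] A. Gilyén, S. Lloyd, I. Marvian, Y. Quek and M. Wilde. Quantum algorithm for Petz recovery channels and pretty good measurements. *Physical Review Letters*, 2022.
- [GSLW19] A. Gilyén, Y. Su, G. H. Low and N. Wiebe. Quantum singular value transformation and beyond. STOC 2019.
- [Hai09] I. Haitner. A parallel repetition theorem for any interactive argument. FOCS 2009.
- [HK25] A. Huang and Y. T. Kalai. Parallel repetition for post-quantum arguments. FOCS 2025.
- [HPWP10] J. Håstad, R. Pass, D. Wikström and K. Pietrzak. An efficient parallel repetition theorem. TCC 2010.
- [Ope26] OpenAI. Quantum parallel repetition. Chapter 6 of *Ten Advances in Mathematics and Theoretical Computer Science*, 2026.
- [PW07] K. Pietrzak and D. Wikström. Parallel repetition of computationally sound protocols revisited. TCC 2007.
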